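\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\let\pa\partial \let\na\nabla \let\al\alpha \let\la\lambda \let\les\lesssim
\def\T{\mathbb T}\def\R{\mathbb R}
\def\cA{\mathcal A}\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cP{\mathcal P}
\def\cN{\mathcal N}\def\cX{\mathcal X}\def\cD{\mathcal D}

\begin{document}

\title[Inviscid limit for Gevrey data]{On the inviscid limit for Gevrey data independent of the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the inviscid limit and the Prandtl expansion in $L^2\cap L^\infty$ for the two-dimensional Navier--Stokes equations with nonslip boundary condition. The initial data are independent of the viscosity, need not be small, and are only of Gevrey class $\frac32$ up to the wall. The structural hypothesis is a sign condition on the initial pressure gradient along the wall. It holds for every datum if the flow is driven by a large enough constant pressure gradient, and for an open set of reflection-symmetric data if there is no force. The proof uses no approximate solution. The Navier--Stokes flow is shown to create its own concavity, which then serves as the weight in the Gevrey estimates.
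\end{abstract}

\maketitle

\section{Introduction}

We consider the Navier--Stokes equations in $\Omega=\T\times\R_+$, driven by a constant mean pressure gradient $G$:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_tu^\nu+u^\nu\cdot\na u^\nu+\na p^\nu-\nu\Delta u^\nu=(G,0),\qquad \na\cdot u^\nu=0,\\
&u^\nu|_{y=0}=0,\qquad u^\nu|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
The pressure is periodic in $x$ and $u^\nu-(Gt,0)\in L^2(\Omega)$. The unforced problem is the case $G=0$. Let $(u^e,p^e)$ solve the Euler equations with the same datum and force, and with $u^e_2|_{y=0}=0$. We set
\[
U=u_1^e|_{y=0},\qquad g=G-\pa_xp^e|_{y=0}=\pa_tU+U\pa_xU .
\]
Prandtl's theory predicts that, as $\nu\to0$,
\begin{equation}\label{exp}
u^\nu(t,x,y)=u^e(t,x,y)+\big(u^p(t,x,y/\sqrt\nu)-U(t,x),\,0\big)+o(1),
\end{equation}
where, for a datum vanishing on the wall,
\begin{equation}\label{P}
\left\{\begin{aligned}
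&\pa_tu^p+u^p\pa_xu^p+v^p\pa_Yu^p-\pa_Y^2u^p=g,\qquad v^p=-\int_0^Y\pa_xu^p\,dY',\\
&u^p|_{Y=0}=0,\qquad u^p|_{Y=+\infty}=U,\qquad u^p|_{t=0}=0 .
\end{aligned}\right.
\end{equation}

For a general smooth datum it is not known whether $u^\nu\to u^e$ in $L^2$; see Kato's criterion \cite{Kato} and the survey \cite{MM}. Leaving aside circular and parallel flows, the positive results for a \emph{fixed} datum rely on analyticity at the wall. Analytic data were treated by Sammartino and Caflisch \cite{SC}, and by other methods in \cite{WWZ,NN}. Maekawa \cite{Mae} treated data whose vorticity vanishes near the wall, and Kukavica, Vicol and Wang \cite{KVW} data which are analytic only near the wall.

The obstacle to lowering the regularity is the instability of the layer. Profiles with an inflection point may have modes growing like $e^{c|n|t}$ at tangential frequency $n$, and then \eqref{exp} is unstable \cite{Gre,GN,BG}. Concave profiles still carry Tollmien--Schlichting modes growing like $e^{c|n|^{2/3}t}$ \cite{GGN}, which singles out the Gevrey class $\frac32$. G\'erard-Varet, Maekawa and Masmoudi \cite{GMM} proved Gevrey stability of concave shear layers. Chen, Wu and Zhang \cite{CWZ} obtained $L^\infty$ stability by a direct resolvent method, for perturbations of size $\nu^{\frac12+\beta}$ with $\beta>0$. In \cite{GMM1}, general concave expansions were shown to be stable under Gevrey-$\frac32$ perturbations of size $\nu^{\frac94}$. In these three works the concave layer is given in advance and is part of the initial datum, which therefore depends on $\nu$.

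Our goal is to remove analyticity from the original problem, in which one datum is fixed and the viscosity has to build the layer. We assume that $u_0$ is divergence free and compactly supported in $\T\times[0,\infty)$, and that for some $A>0$
\begin{equation}\label{data}
u_0|_{y=0}=0,\qquad \|\pa^\al u_0\|_{L^\infty}\le A^{|\al|+1}(|\al|!)^{\frac32}\quad\text{for all }\al\in\mathbb N^2 .
\end{equation}
Solving the Neumann problem for $p^e$ gives $g=G+\cP[u^e]$, where $|D|=|\pa_x|$ and
\begin{equation}\label{cP}
\cP[u]=\int_0^\infty e^{-|D|y}\big(\pa_x|D|(u_1^2-u_2^2)-2\pa_x^2(u_1u_2)\big)\,dy .
\end{equation}
In particular $g_0=G+\cP[u_0]$ is an explicit function of the datum. The \textbf{sign condition} is that one of the following holds.
\begin{itemize}
\item[(A)] (Favorable pressure.) $g_0>0$ on $\T$. We then set $\sigma=1$.
\item[(B)] (No force.) $G=0$, $u_{0,1}$ is odd and $u_{0,2}$ is even in $x$, and the smooth function $g_0/\sin x$ is positive on $\T$. We then set $\sigma=\sin x$.
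\end{itemize}

\begin{theorem}\label{main}
Assume \eqref{data} and either {\rm(A)} or {\rm(B)}. There exist $T,\nu_0,C>0$ such that the following statements hold.
\begin{enumerate}
\item For $0<\nu\le\nu_0$, $0\le t\le T$ and all $j,k\ge0$,
\begin{gather*}
\|\pa_x^j(y\pa_y)^k(u^\nu-u^e)(t)\|_{L^2}\le C^{j+k+1}((j+k)!)^{\frac32}\,\nu^{\frac14},\\
\|u^\nu(t)\|_{L^\infty}+\sqrt\nu\,\|\operatorname{curl}u^\nu(t)\|_{L^\infty}\le C .
\end{gather*}
\item The system \eqref{P} has a solution $u^p$ on $[0,T]$, with $\pa_Y^2u^p/\sigma<0$ for $t>0$, such that
\[
\lim_{\nu\to0}\ \sup_{0\le t\le T}\big\|u^\nu-u^e-\big(u^p(t,x,y/\sqrt\nu)-U,\,0\big)\big\|_{L^\infty(\Omega)}=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item To the best of our knowledge, this is the first proof of the inviscid limit with a nontrivial boundary layer for fixed data which are not analytic at the wall and have no continuous symmetry. By part (2), the rate $\nu^{1/4}$ is sharp.

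\item Every datum satisfying \eqref{data} satisfies (A) when $G$ is large. For (B), take the stream function $a(y-H)(\sin x-\sin2x)$, with $a\not\equiv0$ of Gevrey class $\frac32$ and supported in $[0,1]$. Then
\[
g_0=e^{-H}\sin x\int e^{-y}\big(a'^2-\tfrac52a^2\big)dy+O(e^{-2H}),
\]
and the integral is positive by Poincar\'e's inequality. So (B) holds for large $H$. It is stable under symmetric perturbations which are small in $L^2_yH^4_x$. Adding such a perturbation in a thin strip, one can prescribe any odd Gevrey-$\frac32$ function as the wall vorticity, for instance a nowhere analytic one.

\item We have $\pa_Y^2u^p=-g$ on the wall, and $g$ has mean zero when $G=0$. Hence an unforced layer with $g\not\equiv0$ is never concave for all $x$. In case (B) it is concave for $0<x<\pi$ and convex for $-\pi<x<0$. The symmetry keeps the zeros of $g$ in place.

\item The result is local in time. We do not treat Sobolev data, data violating the sign condition, or data which already contain a layer as in \cite{GMM,CWZ,GMM1}. The index $\frac32$ matches the growth found in \cite{GGN}, but we do not prove that it is optimal in this setting.
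\end{enumerate}
\end{remark}

\section{Sketch of the proof}

\subsection{Reformulation of the problem}
We write $u=u^\nu$ and $\|\cdot\|$ for the $L^2$ norm. Let
\[
\omega=\pa_yu_1-\pa_xu_2,\qquad \theta=\omega-\omega^e,\qquad v=u-u^e=(\pa_y\psi,-\pa_x\psi),\qquad \phi=\psi/y,
\]
with $\psi|_{y=0}=0$. With $L=\pa_t+u\cdot\na-\nu\Delta$, we have
\begin{equation}\label{theta}
L\theta=-v\cdot\na\omega^e+\nu\Delta\omega^e,\qquad\theta|_{t=0}=0 .
\end{equation}
Set $Y=y/\sqrt\nu$, $S=y\pa_y$, $Z^\al=\pa_x^{\al_1}S^{\al_2}$, $\theta_\al=Z^\al\theta$ and $\theta_j=\pa_x^j\theta$. The average $\cA f=y^{-1}\int_0^yf$ is bounded on $L^2$ and $L^\infty$, and $S\cA=\cA S=1-\cA$. Moreover
\begin{equation}\label{ident}
u\cdot\na=u_1\pa_x+bS,\quad b=\frac{u_2}y=-\cA\pa_xu_1,\quad v_1=\phi+S\phi,\quad\frac{v_2}y=-\pa_x\phi .
\end{equation}
As in \cite{Uk}, we factor the Laplacian. Let
\[
\cI\theta=-\int_y^\infty e^{-|D|(y'-y)}\theta\,dy',\qquad \cJ f=\int_0^ye^{-|D|(y-y')}f\,dy',\qquad\Delta^{-1}=\cJ\cI .
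\]
Then $(\pa_y-|D|)\cI=\mathrm{Id}$, $\psi=\Delta^{-1}\theta$ and $v_1=\cI\theta-|D|\psi$. The nonslip condition reads $\cI\theta|_{y=0}=-U$.

We use two standard facts. First, the Euler equations propagate Gevrey regularity up to a flat boundary (see \cite{KV}; an accelerated frame removes $G$). Thus there are $T_0,\rho\in(0,1)$ such that, for $t\le T_0$, $\omega^e$ is supported in a fixed strip and
\begin{equation}\label{Euler}
|Z^\al u^e|+\sum_{|\beta|\le3}|Z^\al\pa^\beta\omega^e|+|\pa_x^{|\al|}\pa_tU|\le C(4\rho)^{-|\al|}(|\al|!)^{\frac32}.
\end{equation}
Second, fix $\nu>0$. The solution $u$ is smooth for $t>0$ and keeps the symmetry of $u_0$. For all $m$ and $\al$, the function $(1+y)^mZ^\al\theta$ is continuous up to $t=0$ and is bounded together with its gradient. After decreasing $\rho$, depending only on $u_0$ and $G$,
\begin{equation}\label{qual}
\sup_{t\le T_0}\|\pa_x^jv(t)\|_{H^2}\le C_\nu(2\rho)^{-j}(j!)^{\frac32}.
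\end{equation}
Indeed $\pa_x$ commutes with the Stokes operator, so the argument of \cite{FT} gives \eqref{qual} near $t=0$ and analyticity in $x$ afterwards. These $\nu$-dependent bounds are only used to know that our norms are finite and to truncate the number of derivatives.

\subsection{Gevrey norms}
Let $K\ge1$ and $0<T\le\min(T_0,1/K)$. For a function $a(t)\ge0$ we define
\begin{gather*}
\la_j=K(j+1),\qquad m_j(t)=\frac{\rho^je^{-\la_jt}}{(j!)^{3/2}},\qquad [a]_j=\sup_{t\le T}m_j(t)a(t),\\
\langle a\rangle_j=\sup_{t\le T}\Big(\la_j\int_0^te^{-\la_j(t-s)}m_j(s)^2a(s)^2ds\Big)^{\frac12}\le[a]_j .
\end{gather*}
Since $KT\le1$, we have for $0\le k\le j$
\begin{equation}\label{m}
\frac{m_j}{m_{j-k}}\le\Big(\frac{(j-k)!}{j!}\Big)^{\frac32},\qquad\frac{m_j}{m_{j+1}}\les(j+1)^{\frac32},\qquad\frac{m_j}{m_km_{j-k}}\les\binom jk^{-\frac32}.
\end{equation}
The weights in $y$ are $\varpi=\min(Y,1)$, $\varpi_j=\min(\la_j^{1/2}Y,1)$ and
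\[
w=(1+y^2)^{-\frac32},\qquad V_j=\frac{\nu^{-1}}{(1+(j+1)Y^2)(1+Y^2)^{1/2}},\qquad W_*=w+V_0 .
\]
They satisfy
\begin{equation}\label{wts}
y^2W_*\les\varpi^2,\qquad\int_0^\infty W_*dy\les\nu^{-\frac12},\qquad y^2V_j\le\frac1{j+1}.
\end{equation}
We write $\|f\|_W=\|W^{-1/2}f\|$, and $\|\cdot\|_{p,2}$ for the norm of $L^p_yL^2_x$. For a large integer $J$, let
\[
\cN(T)=\max_{|\al|\le J}\big[\nu^{-\frac14}\|\varpi\theta_\al\|_{W_*}+\|Z^\al\phi\|_{\infty,2}\big]_{|\al|}.
\]
Lemma \ref{BS} and \eqref{wts} give
\begin{equation}\label{vL2}
[\|Z^\al v\|]_{|\al|}\les\nu^{\frac14}\cN(T),\qquad|\al|\le J .
\end{equation}
The core of the paper is the following a priori estimate.

\begin{proposition}\label{boot}
There exist $K$, $T_*$ and $\nu_0$ such that, if $\nu\le\nu_0$, $T\le T_*$, $J\ge J(\nu)$ and $\cN(T)\le1$, then $\cN(T)\le\frac12$.
\end{proposition}

From now on we assume $\cN(T)\le1$. All implicit constants are independent of $\nu$, $K$, $T$, $J$ and $j$.

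\subsection{Main steps}
\emph{Step 1. Concavity.} The bound $\cN\le1$ forces the wall flux $-\nu\pa_y\omega$ to be close to $g$. The maximum principle then shows that $F=-\pa_y\theta/\sigma$ is nonnegative, up to a term of order one. This is done in Section 3.

\emph{Step 2. Weighted estimates.} In the equation for $\theta_j$, the term $\pa_x^jv_2\,\pa_y\theta$ loses one derivative. Testing against $\theta_j/F$ removes this loss, as in Rayleigh's criterion. The factor $\sigma$ only produces a term involving $\sigma'$, so its sign does not matter. Near $t=0$ the weight is singular, but it almost solves $LF=0$, and the relative entropy identity applies. This is done in Section 4.

\emph{Step 3. Boundary corrector.} The wall value of $\theta$ is lifted by a heat flow. This costs $\la_j^{-3/2}\pa_x$, which is exactly what the class $\frac32$ allows. The estimates are closed in Section 5, and the Prandtl limit is identified in Section 6.

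Several ideas are borrowed. The splitting into a slip problem and a corrector comes from \cite{CWZ,GMM1}. The additional transport corrector, and the regularization of the weight depending on $j$, come from \cite{GMM1}. For the hydrostatic equations, the curvature of the solution itself is used as a weight in \cite{MW,GMV}, and it is propagated by the maximum principle in \cite{GMV}. The new points are the generation of concavity in the Navier--Stokes flow from a datum with no layer, the treatment of the singular and sign-changing weight, and the closure of the estimates at the size of the layer itself, with no asymptotic expansion.

\section{Pointwise estimates and concavity}

We write $|f|_N=\max_{|\al|\le N}\sup|Z^\al f|$, where the supremum is over $(0,T)\times\Omega$. In this section $N$ is any fixed integer and $J$ is large in terms of $N$. The bootstrap only needs $N=4$.

\subsection{Pointwise bounds}

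\begin{proposition}\label{pt}
For $|\al|\le N$ we have
\begin{gather}
|Z^\al u_1|+|Z^\al b|\les\varpi,\qquad|Z^\al u_2|\les\min(y,1),\qquad|Z^\al v|\les Y^{-\frac12},\label{pt1}\\
|Z^\al\theta|\les W_*^{\frac12},\qquad|Z^\al\pa_y\theta|\les W_*,\label{pt2}\\
\big\|\nu\pa_y\theta|_{y=0}+g\big\|_{C^1(\T)}\les\nu^{\frac14}\qquad(0<t\le T).\label{flux}
\end{gather}
\end{proposition}

\begin{proof}
The Sobolev inequality in $x$ gives $|\phi|_N\les1$, hence $|u_1|_N+|b|_N\les1$. The Sobolev inequality in $(x,\log y)$ on $\T\times[y,2y]$ gives $|Z^\al v|\les Y^{-1/2}$, and therefore the bound on $u_2$. For $Y\ge1$ it also gives $|Z^\al\theta|\les Y^{-1/2}W_*^{1/2}$. Since $y^{-2}Y^{-1}\les W_*$ there, we obtain
\begin{equation}\label{far}
|Z^\al\pa_y\theta|\les W_*\qquad\text{for }Y\ge1 .
\end{equation}

Near the wall we use $f^u=Gt+\cI\omega=u_1+y|D|\cA u_1$, which vanishes at $y=0$. Put $R=u\cdot\na u$. Then $|R|_N\les1$ by \eqref{ident}, and $u\cdot\na\omega=\pa_yR_1-\pa_xR_2$. Applying $\cI$ to $L\omega=0$, we find
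\begin{equation}\label{fu}
(\pa_t-\nu\Delta)f^u=\Pi:=G-\cI(u\cdot\na\omega)=G-R_1-|D|\cI R_1+\pa_x\cI R_2 .
\end{equation}
By Lemma \ref{BS}, $|\Pi|_N\les1$. Lemma \ref{heat} then gives $|f^u|_N+\sqrt\nu|\pa_yf^u|_N\les1$. Since $\omega=(\pa_y-|D|)f^u$, it follows that $|\omega|_N\les\nu^{-1/2}$. Consequently
\[
\pa_y\Pi=|D|(\Pi-G)-u_1\pa_x\omega-bS\omega
\]
satisfies $|\pa_y\Pi|_N\les\nu^{-1/2}$, and Lemma \ref{heat} gives $|\pa_y^2f^u|_N\les\nu^{-1}$. Hence $|\pa_y\omega|_N\les\nu^{-1}$. With \eqref{far}, this is the second bound in \eqref{pt2}. The first follows from $S\theta=y\pa_y\theta$ and $\theta=-\int_y^\infty\pa_y\theta$. Since $|\pa_yu_1|_N=|\omega+\pa_xu_2|_N\les\nu^{-1/2}$ and $u_1|_{y=0}=0$, we also get the first bound in \eqref{pt1}.

Finally, $u\cdot\na\omega=(\pa_y^2-\pa_x^2)(u_1u_2)+\pa_x\pa_y(u_1^2-u_2^2)$. Integration by parts gives $\Pi|_{y=0}=G+\cP[u]$. On the wall, \eqref{fu} reduces to $-\nu\pa_y^2f^u=\Pi$. Therefore
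\[
-\nu\pa_y\omega|_{y=0}=G+\cP[u]+\nu|D|\pa_yf^u|_{y=0}.
\]
The last term is $O(\sqrt\nu)$ in $C^1$, and $\|\cP[u]-\cP[u^e]\|_{C^1}\les\nu^{1/4}$ by \eqref{vL2}. This proves \eqref{flux}.
\end{proof}

\subsection{Generation of concavity}
Let $z=Y/\sqrt t$, $\Gamma=e^{-z^2/5}$ and $\Gamma_-=e^{-(z+2)^2/3}$. A direct computation gives
\[
(\pa_t-\nu\pa_y^2)\Gamma=\Big(\frac{z^2}{25}+\frac25\Big)\frac\Gamma t,\qquad(\pa_t-\nu\pa_y^2)\Gamma_-\le-\frac{(z+2)^2}{9t}\Gamma_- .
\]
Since $b$ is bounded, we have for small $t$
\begin{equation}\label{barr}
L\Gamma\ge\frac{1+z^2}{50t}\Gamma,\qquad L\Gamma_-\le-\frac{\Gamma_-}{5t},\qquad|Lw|\les w,\qquad\Gamma^2\les\Gamma_- .
\end{equation}

\begin{proposition}\label{conc}
There exist $T_1,\nu_0,c,M>0$ such that, for $T\le T_1$ and $\nu\le\nu_0$, the function $F=-\pa_y\theta/\sigma$ satisfies
\[
F\ge c\nu^{-1}\Gamma_--Mw,\qquad|LF|\les W_* .
\]
Moreover $|\theta|\les\nu^{-1/2}\Gamma+w$.
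\end{proposition}

\begin{proof}
Put $B_i=C_1e^{C_2t}(\nu^{-i/2}\Gamma+w)$ for $i=1,2$, with $C_1$ and $C_2$ large. We have $|L\theta|\les w$, and $|\theta|\les\nu^{-1/2}$ on the wall. By \eqref{barr} and the maximum principle, $|\theta|\le B_1$. Thus $|\pa_yu_1|+|\pa_yv_1|\les\nu^{-1/2}\Gamma+1$.

Let $q=\pa_y\theta$, and denote by $r$ the right-hand side of \eqref{theta}. Then
\[
L\pa_x\theta=-\pa_xu_1\,\pa_x\theta-\pa_xu_2\,q+\pa_xr,\qquad Lq=-\pa_yu_1\,\pa_x\theta-\pa_yu_2\,q+\pa_yr .
\]
Here $|\pa_xu_1|=|\pa_yu_2|\les1$, $|\pa_xu_2|\les\min(y,1)$, $|\pa_xr|\les w$ and $|\pa_yr|\les(\nu^{-1/2}\Gamma+1)w$. By \eqref{barr}, after enlarging $C_1,C_2$ and for $T_1$ small,
\begin{align*}
LB_1&\ge|\pa_xu_1|B_1+|\pa_xu_2|B_2+|\pa_xr|,\\
LB_2&\ge|\pa_yu_1|B_1+|\pa_yu_2|B_2+|\pa_yr| .
\end{align*}
The wall values are controlled by \eqref{pt2}. The comparison principle for weakly coupled systems yields $|\pa_x\theta|\le B_1$ and $|q|\le B_2$.

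In case (B), any odd function $f$ satisfies $|f|\les|\sigma|\sup_x|\pa_xf|$. We apply this to $u_1$, $v_1$, $\omega^e$ and their $y$-derivatives. In both cases we get $|u_1|\les|\sigma|$ and $|\pa_yu_1|+|\pa_yv_1|\les|\sigma|(\nu^{-1/2}\Gamma+1)$. Each term of $\pa_yr$ contains one of these odd factors. Since $\nu^{-1/2}\Gamma\les\nu^{-1}\Gamma^2+w$, we conclude that
\begin{equation}\label{Lq}
|(L+\pa_yu_2)q|\les|\sigma|(\nu^{-1}\Gamma^2+w).
\end{equation}

We now work on $\{\sigma>0\}$, which suffices by symmetry. Consider
\[
\Xi=-q+\sigma\big(C_3e^{C_4t}w-c\nu^{-1}\Gamma_-\big).
\]
For a function $f=f(t,y)$ we have $L(\sigma f)=\sigma Lf+(u_1\sigma'-\nu\sigma'')f=\sigma(Lf+O(|f|))$. By the sign condition, \eqref{flux} and $g=g_0+O(t)$ in $C^1$, we can fix $c>0$ such that $\Xi\ge0$ on the wall, for $T_1$ and $\nu_0$ small. Also $\Xi\ge0$ at $t=0$, and $\Xi=0$ where $\sigma=0$. By \eqref{barr} and \eqref{Lq}, for $C_4$ large,
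\[
(L+\pa_yu_2)\Xi\ge\sigma\Big(C_3w+\frac{c\,\Gamma_-}{10\nu t}-C(\nu^{-1}\Gamma^2+w)\Big)\ge0,
\]
provided that $C_3$ is large and $T_1$ is small. Hence $\Xi\ge0$, which is the lower bound on $F$.

By \eqref{pt2} and parity,
\begin{equation}\label{ZF}
|Z^\gamma F|\les W_*\quad\text{for }|\gamma|\le2 .
\end{equation}
In case (B), $\pa_xF$ is odd, so $|\pa_xF|\les|\sigma|W_*$. The bound on $LF$ now follows from \eqref{Lq} and
\[
\sigma LF=-Lq-(u_1\sigma'-\nu\sigma'')F+2\nu\sigma'\pa_xF . \qedhere
\]
\end{proof}

\subsection{The weights}
From now on $T\le T_1$ and $\nu\le\nu_0$. We define
\[
W_j=F+2Mw+V_j\ \ge\ Mw+V_j .
\]

\begin{lemma}\label{W}
For all $0\le k\le j$ we have
\begin{gather}
W_j\les W_*\les\min\big(j+1,\,1+(j+1)Y^2\big)W_j,\qquad W_{j-k}\les(k+1)W_j,\label{W1}\\
|LW_j|\les(j+1)W_j,\label{W2}\\
|SW_j|^2+\sum_{|\gamma|\le1}|Z^\gamma\pa_y\theta|^2\les W_jW_* .\label{W3}
\end{gather}
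\end{lemma}

\begin{proof}
The bounds \eqref{W1} follow from \eqref{ZF} and the definition of $V_j$. The bound \eqref{W2} follows from $|LV_j|\les(j+1)V_j$ and $|LF|\les W_*$.

For \eqref{W3} we use Glaeser's inequality: if $f\ge0$ and $|f|+|f''|\le B$ on $[-1,1]$, then $|f'(0)|^2\les Bf(0)$. We apply it to $F+Mw\ge0$, once in the variable $x$ and once in $\log y$. By \eqref{ZF}, this gives $|Z^\gamma F|^2\les W_jW_*$ for $|\gamma|\le1$, and \eqref{W3} follows.
\end{proof}

\section{Linear estimates}

In this section we fix $j$ and write $\la=\la_j$, $W=W_j$ and $\Lambda=(1+\la Y^2)^2$. Since $W\gtrsim V_j$, and by the Cauchy--Schwarz inequality in $y$,
\begin{equation}\label{conv}
\|f\|_W\les\nu^{\frac12}\|\Lambda^{\frac12}f\|,\qquad\|f\|_{1,2}\les\nu^{\frac14}\la^{-\frac14}\|\Lambda^{\frac12}f\|,\qquad\|f\|_{1,2}\les\nu^{-\frac14}\|f\|_W .
\end{equation}

\subsection{Estimates with vanishing wall vorticity}

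\begin{lemma}\label{energy}
There exists $K_0$ such that the following holds for $K\ge K_0$. Let $\kappa\in\{0,1\}$, and let $f$ solve
\[
Lf=Q+\nu\pa_yQ'-\kappa\,\sigma W\pa_x\Delta^{-1}f,\qquad f|_{y=0}=0,\quad f|_{t=0}=0 .
\]
Then
\[
[\|f\|_W]_j+\la^{-\frac12}\langle\sqrt\nu\|\pa_yf\|_W\rangle_j\les\la^{-1}\langle\|\varpi_jQ\|_W\rangle_j+\la^{-\frac12}\langle\sqrt\nu\|Q'\|_W\rangle_j .
\]
\end{lemma}

\begin{proof}
Let $\zeta=f/W$, $E=\int W\zeta^2=\|f\|_W^2$ and $\cD=\nu\int W|\na\zeta|^2$. Expanding $L(W\zeta)$ and integrating by parts, we obtain the relative entropy identity
\[
\frac12E'+\cD+\frac12\int\zeta^2LW=\int\zeta\,Lf .
\]
For $Y\le\la^{-1/2}$ the weight $W$ is comparable to $\nu^{-1}$. Hardy's inequality on this interval gives
\begin{equation}\label{Hardy}
\int W\zeta^2\varpi_j^{-2}\les E+\la^{-1}\cD .
\end{equation}
With $\chi=\Delta^{-1}f$, we have the cancellation
\[
\Big|\int\sigma\,\pa_x\chi\,\Delta\chi\Big|=\frac12\Big|\int\sigma'\big((\pa_y\chi)^2-(\pa_x\chi)^2\big)\Big|\les\|yf\|^2\les E ,
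\]
by Lemma \ref{BS} and \eqref{wts}. Using also \eqref{W2}, we get for $K\ge K_0$
\[
E'+\cD\le\frac\la2E+C\la^{-1}\|\varpi_jQ\|_W^2+C\nu\|Q'\|_W^2 .
\]
We multiply by $e^{-\la(t-s)}m_j(s)^2$ and integrate in $s$. This bounds $[E^{1/2}]_j$ and $\la^{-1/2}\langle\cD^{1/2}\rangle_j$ as claimed. Finally, \eqref{W1} and \eqref{W3} give
\[
\frac{\nu|\pa_yW|^2}{W}=\frac{|SW|^2}{Y^2W}\les\frac{W_*}{Y^2}\les\frac{\la W}{\varpi_j^2}.
\]
Hence $\nu\|\pa_yf\|_W^2\les\cD+\la E$, by \eqref{Hardy}.
\end{proof}

\begin{lemma}\label{loc}
Let $|a|\les1$, and let $f$ solve $(\pa_t+u_1\pa_x-\nu\Delta+a)f=Q$ with $f|_{y=0}=0$ and $f|_{t=0}=0$. For $K$ large,
\[
[\|\Lambda f\|]_j+\la^{-\frac12}\langle\sqrt\nu\|\Lambda\pa_yf\|\rangle_j\les\la^{-1}[\|\Lambda Q\|]_j .
\]
\end{lemma}

\begin{proof}
The weight $\tilde\Lambda=(1+\epsilon\la Y^2)^2$ satisfies $\sqrt\nu|\pa_y\tilde\Lambda|\le2(\epsilon\la)^{1/2}\tilde\Lambda$. Fix $\epsilon$ small and test the equation with $\tilde\Lambda^2f$. This gives
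\[
\frac d{dt}\|\tilde\Lambda f\|^2+\nu\|\tilde\Lambda\na f\|^2\le\frac\la2\|\tilde\Lambda f\|^2+C\la^{-1}\|\tilde\Lambda Q\|^2 .
\]
We conclude as in Lemma \ref{energy}.
\end{proof}

\subsection{Boundary layer corrector}
Let $\theta^b$ solve
\[
(\pa_t-\nu\Delta)\theta^b=0,\qquad\theta^b|_{y=0}=\theta|_{y=0},\qquad\theta^b|_{t=0}=0 .
\]
We put $f^b=\cI\theta^b$, $h=f^b|_{y=0}$, $h_j=\pa_x^jh$ and $\Theta=\theta-\theta^b$. Then $\Theta$ vanishes on the wall, and the nonslip condition becomes
\begin{equation}\label{h}
h=-U-\cI\Theta|_{y=0}.
\end{equation}

\begin{lemma}\label{corr}
For every $\al$ and $j$,
\[
[\|Z^\al f^b\|_{\infty,2}]_j+\nu^{\frac14}\la^{\frac14}[\|Y\Lambda\,\theta^b_\al\|]_j\le C^{\al_2+1}\al_2!\,[\|h_{\al_1}\|]_j .
\]
\end{lemma}

\begin{proof}
The function $f^b$ solves the heat equation with boundary value $h$. Thus
\[
f^b(t)=\int_0^tP(\tau,Y)\,e^{\nu\tau\pa_x^2}h(t-\tau)\,d\tau,\qquad P(\tau,Y)=\frac{Ye^{-Y^2/4\tau}}{\sqrt{4\pi}\,\tau^{3/2}},
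\]
and $\theta^b=(\pa_y-|D|)f^b$. Cauchy's estimates in the variable $\log Y$ give
\[
|S^kP|\le C^{k+1}k!\,\frac{Ye^{-Y^2/8\tau}}{\tau^{3/2}},\qquad|S^k\pa_YP|\le C^{k+1}k!\,\frac{e^{-Y^2/8\tau}}{\tau^{3/2}} .
\]
The first kernel is integrable in $\tau$, uniformly in $Y$. This bounds $Z^\al f^b$. The operator $|D|e^{\nu\tau\pa_x^2}$ has norm at most $(\nu\tau)^{-1/2}$ on $L^2_x$. Therefore
\[
\|Y\Lambda\theta^b_\al(t)\|\le C^{\al_2+1}\al_2!\,\nu^{-\frac14}\int_0^t\tau^{-\frac34}(1+\la\tau)^2\|h_{\al_1}(t-\tau)\|\,d\tau .
\]
It remains to note that $\int_0^\infty\tau^{-3/4}(1+\la\tau)^2e^{-\la\tau}d\tau=C\la^{-1/4}$.
\end{proof}

\section{Nonlinear estimates in Gevrey class}

We introduce the stronger quantity
\[
\cX=\max_{|\al|=j\le J}\big[\nu^{-\frac14}\|\varpi\Theta_\al\|_{W_j}+\|\Theta_\al\|_{1,2}+\|h_j\|\big]_j ,
\]
which is finite. By \eqref{m}, $[\|h_{\al_1}\|]_{|\al|}\le(\al_2!)^{-3/2}\cX$. Hence Lemma \ref{corr}, Lemma \ref{BS} and \eqref{conv} give
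\begin{equation}\label{NX}
[\|\varpi\theta_\al\|_{W_j}]_j\les\nu^{\frac14}\cX\quad(|\al|=j\le J),\qquad\cN(T)\les\cX .
\end{equation}
We have $\|h_j\|\le\|\theta^b_j\|_{1,2}\les\sup_t\|\theta_j|_{y=0}\|$. So by \eqref{qual} there is $J(\nu)$ such that, for $J\ge J(\nu)$,
\[
[\|h_{J+1}\|]_{J+1}+[\|h_{J+2}\|]_{J+2}+\nu^{-\frac14}[\|\pa_x^{J+1}v\|]_{J+1}\le1 .
\]
Writing $H=1+\cX$, we then have for all $j\le J$ and $i\le2$
\begin{equation}\label{up}
[\|h_{j+i}\|]_j\les(j+1)^{\frac{3i}2}H,\qquad[\|\pa_x^{j+1}v\|]_j\les(j+1)^{\frac32}\nu^{\frac14}.
\end{equation}

We apply $Z^\al$ to \eqref{theta} and use $S^k\pa_y^2=\pa_y^2(S-2)^k$. This gives
\begin{equation}\label{Theta}
L\Theta_\al=Q_\al-u\cdot\na\theta^b_\al+\nu\pa_yQ'_\al ,
\end{equation}
where
\begin{align*}
Q_\al&=-\sum_{0<\beta\le\al}\binom\al\beta\big(Z^\beta u_1\,\pa_x\theta_{\al-\beta}+Z^\beta b\,S\theta_{\al-\beta}\big)-Z^\al(v\cdot\na\omega^e)+\nu Z^\al\Delta\omega^e,\\
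Q_\al'&=\sum_{k=1}^{\al_2}\binom{\al_2}k(-2)^k\pa_y\Theta_{\al-ke_2}.
\end{align*}
We call $\al$ \emph{principal} if $\al=(j,0)$ with $j\ge3$. For such $\al$ we put $\tilde Q_\al=Q_\al+\pa_x^jv_2\,\pa_y\theta$, which removes the term losing a derivative. Otherwise we put $\tilde Q_\al=Q_\al$.

\subsection{The commutators}

\begin{lemma}\label{comm}
For $|\al|=j\le J$, we have $[\|\varpi_j\tilde Q_\al\|_{W_j}]_j\les K^{\frac12}(j+1)\nu^{\frac14}H$.
\end{lemma}

\begin{proof}
On the support of $\omega^e$ we have $W_j\gtrsim1$. By \eqref{Euler}, \eqref{m} and \eqref{vL2}, the terms containing $\omega^e$ contribute $O(\nu^{1/4})$.

In the sum, put $\gamma=\al-\beta$, $k=|\beta|$ and $l=|\gamma|=j-k$. Recall that $\sum_{|\beta|=k}\binom\al\beta=\binom jk$. When $k\ge3$, we split $u=u^e+v$ in the factors $Z^\beta u_1$ and $Z^\beta b$.

\emph{Case 1: $k\le2$.} By \eqref{pt1}, the term is bounded by $\varpi$ times derivatives of $\theta$ of order $l+1\in\{j-1,j\}$. By \eqref{W1} and \eqref{NX}, its contribution is at most
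\[
C\binom jk\frac{m_j}{m_{j-k+1}}\,\nu^{\frac14}\cX\les j\nu^{\frac14}\cX .
\]

\emph{Case 2: the part $v$, with $k\ge3$ and $l\le2$.} By \eqref{pt2} and \eqref{W1},
\[
\|Z^\beta v_1\,\pa_x\theta_\gamma\|_{W_j}\les j^{1/2}\|Z^\beta v\|,
\]
and $\binom jlm_j/m_{j-l}\les1$. By \eqref{vL2}, these terms contribute $O(j^{1/2}\nu^{1/4})$.

Next consider $Z^\beta(v_2/y)S\theta_\gamma$, where $S\theta_\gamma=Z^\gamma(y\pa_y\theta)$. By \eqref{wts} and \eqref{W3}, $|S\theta_\gamma|^2\les W_j$ for $l\le1$. By \eqref{pt2} and \eqref{W1}, $|S\theta_\gamma|^2\les jW_j$ for $l=2$. Also $\|Z^\beta(v_2/y)\|\les\|\pa_xZ^\beta v_1\|$. The contributions of $l=1$ and $l=2$ are therefore at most
\[
Cj\,\nu^{\frac14}\qquad\text{and}\qquad Cj^2\cdot j^{\frac12}\cdot\frac{m_j}{m_{j-1}}\,\nu^{\frac14}\les j\nu^{\frac14}.
\]
If $l=0$ and $\al$ is principal, this term has been removed. If $l=0$ and $\al_2\ge1$, then $Z^\al(v_2/y)=-(1-\cA)\pa_xZ^{\al-e_2}v_1$ has order $j$, and it contributes $O(\nu^{1/4})$.

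In the two remaining cases we use the crude bound
\begin{equation}\label{crude}
\|\varpi_jf\|_{W_j}\les\la_j^{\frac12}(j+1)^{\frac12}\|\varpi f\|_{W_*}=K^{\frac12}(j+1)\|\varpi f\|_{W_*}.
\end{equation}

\emph{Case 3: the part $v$, with $k,l\ge3$.} By \eqref{ident}, the term is a sum of products of a derivative of $\phi$ of order at most $k+1$ and a derivative of $\theta$ of order $l+1$. Let $n=\min(k,l)$. We apply the Sobolev inequality in $x$ to the factor of lower order. Since $\cN\le1$, the norm $\|\varpi\,\cdot\|_{W_*}$ of the product is at most $C\nu^{1/4}/(m_{n+2}m_{j-n+1})$. By \eqref{m}, it suffices to observe that
\[
\sum_{3\le n\le j/2}\binom jn\frac{m_j}{m_{n+2}m_{j-n+1}}\les j^{\frac32}\sum_{3\le n\le j/2}\binom jn^{-\frac12}n^3\les1 .
\]
Here we used $\binom jn=\binom j3\binom{j-3}{n-3}/\binom n3\gtrsim j^32^nn^{-3}$.

\emph{Case 4: the part $u^e$, with $k\ge3$.} By \eqref{Euler}, $|Z^\beta u^e_1|+|Z^\beta(u^e_2/y)|\les2^{-k}/m_k$. Since $\binom jk\ge\binom{l+3}3$,
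\[
\sum_{3\le k\le j}\binom jk\frac{2^{-k}m_j}{m_km_{l+1}}\les\sum_{3\le k\le j}2^{-k}\binom jk^{-\frac12}(l+1)^{\frac32}\les1 .
\]
Together with \eqref{crude}, this completes the proof.
\end{proof}

For $|\al|=j$, we set
\[
\eta=K^{-\frac12}\nu^{\frac14}H,\qquad E_\al=\la_j^{-\frac12}\langle\sqrt\nu\|\pa_y\Theta_\al\|_{W_j}\rangle_j .
\]

\subsection{Principal derivatives}

\begin{proposition}\label{princ}
If $\al=(j,0)$ with $3\le j\le J$, then
\[
\big[\|\varpi\Theta_j\|_{W_j}+\nu^{\frac14}\|\Theta_j\|_{1,2}\big]_j\les\eta,\qquad E_\al\les(j+1)^{\frac14}\eta .
\]
\end{proposition}

\begin{proof}
We use the notation of Section 4 and split $\Theta_j=\Theta^1+\Theta^2$, where
\[
(\pa_t+u_1\pa_x-\nu\Delta)\Theta^1=-u_1\pa_x\theta^b_j,\qquad\Theta^1|_{y=0}=0,\quad\Theta^1|_{t=0}=0 .
\]

\emph{Estimate of $\Theta^1$.} We apply Lemma \ref{loc} to $\Theta^1$, and also to $\pa_x\Theta^1$ with $a=\pa_xu_1$. Recall that $|u_1|+|\pa_xu_1|\les Y$. Lemma \ref{corr}, \eqref{up} and the identity $\la^{-5/4}(j+1)^{3/2}=K^{-3/2}\la^{1/4}$ give
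\begin{multline}\label{Th1}
[\|\Lambda\Theta^1\|]_j+\la^{-\frac12}\langle\sqrt\nu\|\Lambda\pa_y\Theta^1\|\rangle_j+(j+1)^{-\frac32}[\|\Lambda\pa_x\Theta^1\|]_j\\
\les\nu^{-\frac14}K^{-\frac32}\la^{\frac14}H .
\end{multline}
By \eqref{conv} and $Y\Lambda^{1/2}\le\la^{-1/2}\Lambda$, the part $\Theta^1$ satisfies the bounds of the proposition.

Put $\theta^c=\theta^b_j+\Theta^1$. From Lemma \ref{corr} and \eqref{Th1},
\[
[\|Y\Lambda^{\frac12}\pa_x\theta^c\|]_j\les\nu^{-\frac14}\la^{-\frac14}(j+1)^{\frac32}H .
\]
By \eqref{wts}, Lemma \ref{BS} and \eqref{conv}, it follows that
\begin{equation}\label{s1}
[\|W\pa_x\Delta^{-1}\theta^c\|_W]_j\les\nu^{-\frac14}[\|y\pa_x\theta^c\|_{1,2}]_j\les\nu^{\frac14}\la^{-\frac12}(j+1)^{\frac32}H .
\end{equation}
Moreover $|u_2\pa_y\theta^c|\les Y|S\theta^b_j|+Y^2\sqrt\nu|\pa_y\Theta^1|$ and $Y^2\Lambda^{1/2}\le\la^{-1}\Lambda$. Hence
\begin{equation}\label{s2}
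\langle\|u_2\pa_y\theta^c\|_W\rangle_j\les\nu^{\frac14}\la^{-\frac14}H .
\end{equation}

\emph{Estimate of $\Theta^2$.} We have $\pa_y\theta=-\sigma F$ and $\pa_x^jv_2=-\pa_x\Delta^{-1}(\theta^c+\Theta^2)$. Thus \eqref{Theta} gives
\[
L\Theta^2+\sigma W\pa_x\Delta^{-1}\Theta^2=\tilde Q_\al-u_2\pa_y\theta^c-\sigma W\pa_x\Delta^{-1}\theta^c-\sigma(W-F)\pa_x^jv_2 .
\]
Here $W-F=2Mw+V_j\les W$. By \eqref{wts} and Hardy's inequality,
\[
\|(W-F)\pa_x^jv_2\|_W\les\|\pa_x^jv\|+(j+1)^{-\frac12}\|\pa_x^{j+1}v\| .
\]
By \eqref{up}, the norm $[\,\cdot\,]_j$ of this quantity is $O((j+1)\nu^{1/4})$. Combining this with Lemma \ref{comm}, \eqref{s1} and \eqref{s2}, we see that the whole right-hand side $Q$ of the equation satisfies
\[
\langle\|\varpi_jQ\|_W\rangle_j\les K^{\frac12}(j+1)\nu^{\frac14}H=\la\eta .
\]
Lemma \ref{energy} with $\kappa=1$ yields
\[
[\|\Theta^2\|_W]_j+\la^{-\frac12}\langle\sqrt\nu\|\pa_y\Theta^2\|_W\rangle_j\les\eta .
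\]
The last inequality in \eqref{conv} completes the proof.
\end{proof}

\subsection{The other derivatives}

\begin{proposition}\label{other}
If $|\al|=j\le J$ and $\al$ is not principal, then $[\|\Theta_\al\|_{W_j}]_j\les\eta$.
\end{proposition}

\begin{proof}
We have $|u\cdot\na\theta^b_\al|\les Y(|\theta^b_{\al+e_1}|+|\theta^b_{\al+e_2}|)$. By \eqref{conv} and Lemma \ref{corr},
\[
[\|u\cdot\na\theta_\al^b\|_{W_j}]_j\le\nu^{\frac14}C^{\al_2+1}(\al_2+1)!\,\big[\|h_{\al_1}\|+\|h_{\al_1+1}\|\big]_j\les\nu^{\frac14}H .
\]
Indeed, if $\al_2\ge1$, the bracket is at most $C((\al_2-1)!)^{-3/2}\cX$ by \eqref{m}. If $\al_2=0$, then $j\le2$ and \eqref{up} applies.

For any $a$ and $k\le j$, the definition of $\langle\cdot\rangle_j$ gives
\[
\la_j^{-\frac12}\langle a\rangle_j\le\Big(\frac{(j-k)!}{j!}\Big)^{\frac32}\la_{j-k}^{-\frac12}\langle a\rangle_{j-k}.
\]
Using \eqref{W1} and $\binom{\al_2}k\le\frac{j!}{k!(j-k)!}$, we deduce that
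\begin{align*}
\la_j^{-\frac12}\langle\sqrt\nu\|Q'_\al\|_{W_j}\rangle_j&\les\sum_{k=1}^{\al_2}\frac{2^k(k+1)^{\frac12}}{k!}\Big(\frac{(j-k)!}{j!}\Big)^{\frac12}E_{\al-ke_2}\\
&\les(j+1)^{-\frac14}e_{j-1},
\end{align*}
where $e_j=\max_{|\beta|\le j}(|\beta|+1)^{-1/4}E_\beta$ and $e_{-1}=0$. Lemma \ref{energy} with $\kappa=0$ and Lemma \ref{comm} now give
\begin{equation}\label{rec}
[\|\Theta_\al\|_{W_j}]_j+E_\al\les\eta+(j+1)^{-\frac14}e_{j-1}.
\end{equation}
Together with Proposition \ref{princ}, this shows that
\[
e_j\le\max\big(e_{j-1},\ C\eta+C(j+1)^{-1/2}e_{j-1}\big).
\]
Since $C(j+1)^{-1/2}\le\frac12$ for all but finitely many $j$, we get $e_j\les\eta$ uniformly in $j$. The claim follows from \eqref{rec}.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Proposition \ref{boot}]
Since $U|_{t=0}=0$, \eqref{Euler} gives $[\|\pa_x^jU\|]_j\les T\le K^{-1}$. By \eqref{h}, $\|h_j\|\le\|\pa_x^jU\|+\|\Theta_j\|_{1,2}$. Propositions \ref{princ} and \ref{other}, with \eqref{conv}, therefore give
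\[
\cX\les K^{-\frac12}(1+\cX).
\]
For $K$ large we deduce from \eqref{NX} that $\cN(T)\les\cX\les K^{-1/2}$. We fix $K$ so that $\cN(T)\le\frac12$, and take $T_*=\min(T_0,T_1,1/K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1)]
For fixed $\nu$ and $J$, the function $\cN$ is continuous and $\cN(0)=0$. Hence $\cN(T_*)\le\frac12$ for every $J\ge J(\nu)$. The estimates now follow from \eqref{vL2} and Proposition \ref{pt}.
\end{proof}

\section{The Prandtl expansion}

We prove Theorem \ref{main} (2) with $T=T_*$. The results of Section 3 now hold for every $N$.

\subsection{Compactness}
In the variables $(t,x,Y)$, the functions $\pa_x^k\pa_Y^lf^u$ with $l\le2$, and $\pa_t\pa_x^kf^u$, are bounded uniformly in $\nu$. Also $Z^\al(u_1-f^u)=O(y)$. So every sequence $\nu\to0$ has a subsequence along which $u_1(t,x,\sqrt\nu Y)$ converges locally uniformly, together with its $x$-derivatives and its first $Y$-derivative. We call the limit $u^p$.

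Since $\pa_y\cI=\mathrm{Id}+|D|\cI$, the last two terms of \eqref{fu} are Lipschitz in $y$, uniformly in $\nu$. As $R_1$ vanishes on the wall,
\[
\Pi=G+\cP[u]-u_1\pa_xu_1-bSu_1+O(y).
\]
Because $G+\cP[u]\to g$, the limit solves the equation in \eqref{P}, and it vanishes at $t=0$ and at $Y=0$. By \eqref{pt1}, $|u^p-U|\les Y^{-1/2}$. Proposition \ref{conc} gives
\begin{equation}\label{class}
|\pa_Yu^p|\les\Gamma,\qquad c\,\Gamma_-\le-\pa_Y^2u^p/\sigma\les1 .
\end{equation}
By parabolic regularity in $(t,Y)$, $u^p$ is smooth up to $Y=0$ for $t>0$.

For $Y\ge Y_0$, both $v_1$ and $u^p-U$ are $O(Y_0^{-1/2})$. For $Y\le Y_0$, we have $u^e_1=U+O(\sqrt\nu Y_0)$. Finally $|v_2|\les\min(y,Y^{-1/2})\les\nu^{1/6}$. So \eqref{exp} holds uniformly along the subsequence.

\subsection{Uniqueness of the limit}
It remains to show that two limits $u^1$ and $u^2$ coincide. We use an $L^1$ argument in Crocco variables, in the spirit of \cite{OS,XZZ}. By symmetry we work on $\{\sigma>0\}$. There, by \eqref{class}, $u^i$ increases strictly from $0$ to $U$ when $t>0$. Let $\tau_i(t,x,\xi)$ be $\pa_Yu^i$ regarded as a function of $\xi=u^i\in(0,U)$. Then
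\[
(\pa_t+\xi\pa_x)\frac1{\tau_i}+\pa_\xi\Big(\frac g{\tau_i}+\pa_\xi\tau_i\Big)=0,\qquad\Big(\frac g{\tau_i}+\pa_\xi\tau_i\Big)\Big|_{\xi=0}=0 .
\]
Put $\delta=|1/\tau_1-1/\tau_2|$ and $d=|\tau_1-\tau_2|$. Kato's inequality gives
\[
(\pa_t+\xi\pa_x)\delta+\pa_\xi(g\delta-\pa_\xi d)\le0,
\]
with zero flux at $\xi=0$. We test with $\chi=(U-\xi-\epsilon)_+$, whose support avoids $\{t=0\}$ and $\{\sigma=0\}$. On this support, $(\pa_t+\xi\pa_x+g\pa_\xi)\chi=-(U-\xi)\pa_xU$. Hence
\[
\iint\chi\delta\,d\xi dx\,\Big|_{t}\le C\int_0^t\iint(U-\xi)\delta\,d\xi dx\,ds+\int_0^t\int_{\{U>\epsilon\}}d|_{\xi=U-\epsilon}\,dx\,ds .
\]
By \eqref{class}, $\tau_i^2\les U-\xi$, so the last term is $O(\sqrt\epsilon)$. Moreover $\int(U-\xi)\tau_i^{-1}d\xi=\int(U-u^i)\,dY\les1$. Letting $\epsilon\to0$ and applying Gronwall's inequality, we get $\tau_1=\tau_2$. Since $Y=\int_0^{u^i}d\xi/\tau_i$, it follows that $u^1=u^2$. This completes the proof of Theorem \ref{main}.\qed

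\appendix

\section{Estimates of the Biot--Savart law}

\begin{lemma}\label{BS}
Let $f=\cI\theta$, $\psi=\cJ f$ and $\phi=\psi/y$. With $c_k=C^{k+1}\al_2!/(\al_2-k)!$ and sums over $0\le k\le\al_2$,
\begin{align*}
\|Z^\al\na\psi\|&\le\sum c_k\|y\theta_{\al-ke_2}\|,&\|Z^\al f\|_{\infty,2}&\le\sum c_k\|\theta_{\al-ke_2}\|_{1,2},\\
\|Z^\al\phi\|_{\infty,2}&\le\sum c_k\|Z^{\al-ke_2}f\|_{\infty,2},&\|\psi\|_{\infty,2}&\le\|y\theta\|_{1,2}.
\end{align*}
For $|\al|=j$ we have $\sum c_km_j/m_{j-k}\les1$. The operators $|D|$, $|D|\cI$ and $\pa_x\cI$ are bounded from $|\cdot|_{N+3}$ to $|\cdot|_N$.
\end{lemma}

\begin{proof}
On the Fourier mode $n$,
\[
f(y)=-y\int_1^\infty e^{-|n|y(r-1)}\theta(yr)\,dr,\qquad\phi(y)=\int_0^1e^{-|n|y(1-r)}f(yr)\,dr .
\]
We apply $S^{\al_2}$ by the Leibniz rule. For $s\ge0$,
\[
|(s\pa_s)^ke^{-s}|+|(s\pa_s+1)^ke^{-s}|\le C^{k+1}k!\,e^{-s/2}.
\]
Hence $Z^\al\cI$ and $Z^\al\cJ$ are sums of operators acting on $Z^{\al-ke_2}$, whose kernels are bounded by $c_ke^{-|n||y-y'|/2}$. The two $L^\infty_yL^2_x$ bounds follow from Minkowski's inequality. The $L^2$ bound follows from $\na\psi=(\pa_x\cJ f,\,f-|D|\cJ f)$, Young's inequality, and Hardy's inequality $\|\int_y^\infty|\theta|\|\le2\|y\theta\|$. The bound on $\psi$ holds because the Dirichlet Green function of $\pa_y^2-n^2$ is bounded by $\min(y,y')$.

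By \eqref{m}, $c_km_j/m_{j-k}\le C^{k+1}(k!)^{-1/2}$, which is summable. The last statement follows from the same kernel bounds, after summing over $n\ne0$.
\end{proof}

\section{Estimates of the heat semigroup}

\begin{lemma}\label{heat}
Let $T\le1$, and let $f$ be a bounded solution of
\[
(\pa_t-\nu\Delta)f=\Pi,\qquad f|_{y=0}=0,\qquad f|_{t=0}=f_0,
\]
where $f_0$ is smooth and $f_0|_{y=0}=0$. Then
\begin{align*}
|f|_N+\sqrt\nu\,|\pa_yf|_N&\les|\Pi|_N+|f_0|_N+|\pa_yf_0|_N,\\
\nu|\pa_y^2f|_N&\les|\Pi|_N+\sqrt\nu\,|\pa_y\Pi|_N+|\pa_y^2f_0|_N .
\end{align*}
\end{lemma}

\begin{proof}
We extend all functions oddly in $y$ and use Duhamel's formula. The heat flow in $x$ preserves the norms $|\cdot|_N$. For convolution in $y$ we have
\[
S(k*\Pi)=((S+1)k)*\Pi+k*S\Pi .
\]
If $k$ is the one-dimensional heat kernel at time $\nu\tau$, then $(S+1)^ik$ and $\sqrt{\nu\tau}\,(S+1)^i\pa_yk$ are bounded in $L^1_y$ for each $i$. This gives the first estimate.

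For the second estimate, we put one $y$-derivative on the odd extension of $\Pi$. This produces the even extension of $\pa_y\Pi$, which is treated as before, and the term $2\Pi|_{y=0}\,\delta_{y=0}$. The latter contributes
\[
-\int_0^tP(\tau,Y)\,e^{\nu\tau\pa_x^2}\Pi(t-\tau)|_{y=0}\,d\tau
\]
to $\nu\pa_y^2f$, with $P$ as in Lemma \ref{corr}. Since $\int_0^\infty|S^iP|\,d\tau\le C_i$, this term is controlled by $|\Pi|_N$. The odd extension of $f_0$ is $C^{1,1}$, so it produces no such term.
\end{proof}

\end{document}
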